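\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathbb{P}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}

\title[$C^{1+\alpha}$-Genericity of Ergodicity]{$C^{1+\alpha}$-Genericity of Ergodicity for Symplectic and Volume-Preserving Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

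\begin{document}

\begin{abstract}
For every $d\ge 3$ there is $\alpha_d>0$ such that, for $0<\alpha<\alpha_d$, a
$C^{1+\alpha}$-generic symplectic, Hamiltonian or volume-preserving diffeomorphism
of a closed connected $d$-dimensional manifold is ergodic. No hyperbolicity is
assumed. In particular, the generic transitivity on which the $C^1$ theory of
conservative systems is built holds in a H\"older topology, where Pesin theory is
available. The proof uses a bounded number of random perturbations, supported on
nested sets, at scales that are polynomial in the size of the perturbation.
\end{abstract}

\maketitle

\section{Introduction}

Ergodicity is the property that allows time averages to be replaced by space
averages. A diffeomorphism $f$ that preserves a smooth probability measure is
\emph{ergodic} if every invariant measurable set has measure zero or one. In that
case almost every orbit is equidistributed, and so $f$ is transitive.

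Whether a typical conservative system is ergodic depends on the topology. Generic
volume-preserving homeomorphisms are ergodic, by Oxtoby and Ulam \cite{OU}. In the
$C^r$ topology with $r$ large, KAM theory gives open sets of non-ergodic maps, both
symplectic and volume-preserving \cite{Po,Y}. Our main result places the H\"older
classes just above $C^1$ on the ergodic side.

Throughout, $M$ is a closed connected manifold of dimension $d\ge3$, and $\omega$ is
a smooth symplectic form or a smooth volume form. We write $|A|$ for the induced
volume of a set, normalized by $|M|=1$. We denote by
$\diff^{1+\alpha}_\omega(M)$ the closure of the smooth $\omega$-preserving
diffeomorphisms in the space of $C^{1+\alpha}$ diffeomorphisms. It is a Baire space.

\begin{mainthm}\label{t.ergodic}
There is $\alpha_d>0$, depending only on $d$, such that for $0<\alpha<\alpha_d$ the
ergodic diffeomorphisms contain a residual subset of $\diff^{1+\alpha}_\omega(M)$.
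If $\omega$ is symplectic, the same holds in the $C^{1+\alpha}$ closure of the
smooth Hamiltonian diffeomorphisms.
\end{mainthm}

Thus a $C^{1+\alpha}$-generic map is transitive, and none of its periodic orbits is
Lyapunov stable, not even the totally elliptic ones. Its Lyapunov exponents are
constant almost everywhere, and by Pesin's formula the sum of the positive ones is a
lower bound for the topological entropy. The exponent $\alpha_d$ that we obtain is
very small and we do not compute it. The proof does not cover surfaces.

Let us place this among earlier results. Bonatti and Crovisier \cite{BC} proved that
$C^1$-generic volume-preserving diffeomorphisms are transitive, and Arnaud, Bonatti
and Crovisier \cite{ABC} proved the symplectic version. The latter theorem underlies
the work of Catalan and Horita \cite{CH}, which is our starting point. They show that
a $C^1$-generic symplectic diffeomorphism is Anosov, partially hyperbolic, or has
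dense totally elliptic points, and they bound its topological entropy from below by
central Lyapunov exponents of periodic orbits. In the absence of domination this
bound was later sharpened to a formula \cite{C,BCF}. Ergodicity is $C^1$-generic among
partially hyperbolic symplectic diffeomorphisms, by Avila, Bochi and Wilkinson
\cite{ABW}, and $C^1$-generic volume-preserving diffeomorphisms with positive metric
entropy are ergodic, by Avila, Crovisier and Wilkinson \cite{ACW}.

These results rely on perturbation lemmas that are specific to $C^1$, and few
substitutes are known in finer topologies; see \cite[Section 2.10]{Cr}. The smooth
closing lemma of Asaoka and Irie \cite{AI} is two-dimensional. We know of no
published theorem giving generic transitivity on arbitrary manifolds in a topology
finer than $C^1$.

Theorem~\ref{t.ergodic} follows from a quantitative perturbation result. We call a
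diffeomorphism $h$ \emph{admissible} if it is smooth, preserves $\omega$, and is
Hamiltonian when $\omega$ is symplectic.

\begin{mainthm}\label{t.break}
There are $c_0,C_0>0$, depending only on $d$, with the following property. For every
measurable set $A_0$ with $0<|A_0|<1$ there is $\epsilon_0>0$ such that, for every
smooth $\omega$-preserving diffeomorphism $f_0$ and every large enough $D$, there is
an admissible $h$ with
\[
\|h-\id\|_{C^1}\le D^{-c_0},\qquad \|h\|_{C^2}\le D^{C_0},
\]
such that every $(f_0\circ h)$-invariant set $A$ satisfies
$|A\triangle A_0|>\epsilon_0$.
\end{mainthm}

The paper is organized as follows. Section~\ref{s.prelim} collects the elementary
perturbations and the inequalities that we quote. Section~\ref{s.baire} deduces
Theorem~\ref{t.ergodic} from Theorem~\ref{t.break}. Section~\ref{s.break} proves
Theorem~\ref{t.break}, assuming Proposition~\ref{p.mix}. Section~\ref{s.random}
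studies the random perturbations that are used in Section~\ref{s.mix} to prove that
proposition.

\medskip

We close the introduction with an outline of the argument. A bump of radius $\rho$
that moves points by $\rho/K$ has $C^{1+\alpha}$ size about $K^{-1}\rho^{-\alpha}$.
So we cannot fix $K$ and let $\rho\to0$, as one does in $C^1$. Every scale has to be
a fixed power of $K$.

The first step is geometric. After a preliminary perturbation, the points that return
very close to themselves are too few to separate $M$. Away from them we build disjoint
towers, in the spirit of \cite{PR,BC}. Along each tower either the derivative is
strongly distorted or the time is long. In both cases we may move points inside two
transverse families of very thin sets.

Next we choose these moves at random, once and for all. An orbit is unlikely to meet
the same thin set twice during $k$ visits to the towers, where $k$ is a small power
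of $D$. During that time it behaves like a Markov chain. This is far shorter than the
time needed to cross $M$, so we renormalize. We pass to the first return map to a
family of much smaller balls, show that the graph formed by these balls is better
connected than the previous one, and perturb again inside them. After a bounded number
of rounds the graph has good expansion, and after boundedly many more all invariant
sets are nearly equidistributed among the towers.

Several ideas are borrowed. Comparing a fixed random medium with a Markov chain until
the first recollision is classical for the Lorentz gas \cite{G}; see \cite{EGH} for a
multiscale version. Controlling all the cuts of a random graph by counting them is due
to Karger \cite{K}, and our renormalization was suggested by the randomized Gaussian
elimination of Kyng and Sachdeva \cite{KyS}. The iteration argument in
Proposition~\ref{p.returns} is related to that of Shub and Sullivan \cite{SS}. The
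generic continuity of the ergodic decomposition, used in Section~\ref{s.baire}, is due
to Avila and Bochi \cite{AB}.

\section{Preliminaries}\label{s.prelim}

The letters $c,C$ denote positive constants that depend only on $d$ and may change
from line to line. Constants in $O(\cdot)$ may also depend on $M$, $f_0$ and $A_0$.
The symbol $o(1)$ refers to $D\to\infty$, or to $G\to\infty$ in statements where $G$ is
the large parameter. We fix a finite atlas in which $\omega$ is standard. For each
$x\in M$ we choose a chart centered at $x$, of uniform size, by translating a chart of
the atlas. If $B$ is a ball or a cube, $2B$ is its concentric double.

\subsection{Elementary perturbations}\label{ss.kicks}

Let $B(z,\rho)\subset\R^d$ and $e\in\R^d$. Cutting off a Hamiltonian, or a primitive
$(d-2)$-form, of the constant field $e$ gives an $\omega$-preserving field $Z_e$. It is
linear in $e$, compactly supported in $B(z,\rho)$, equal to $e$ on $B(z,\rho/2)$, and
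$\|D^jZ_e\|\le C|e|\rho^{-j}$ for $j\le2$.

For $K\ge8$, a \emph{kick of strength $1/K$} is a map $\exp Z_e\circ\exp Z_{e'}$ with
$|e|,|e'|\le\rho/K$. It moves points by at most $C\rho/K$, its derivative is
$C/K$-close to the identity, and its second derivative is at most $C/(K\rho)$. On the
\emph{core} $B(z,\rho/4)$ it is the translation by $e+e'$.

The kick is \emph{random} if $e,e'$ are independent and uniform in $B(0,\rho/K)$. A
random kick $h$ has the same law as its inverse. The operator $Pu=\E(u\circ h)$ is the
square of a self-adjoint contraction of $L^2$, so $0\le P\le I$.

\subsection{Orbit segments of polynomial size}

Let $f=f_0\circ h_1$, where $\|h_1-\id\|_{C^1}=O(\eps)$. The \emph{size} at $x$ of an
interval of integers $[s,t]$ is the largest of the numbers $t-s$ and
$\|Df^{j-i}(f^ix)\|$, for $i,j\in[s,t]$ in either order. The size of the union of two
intervals with a common endpoint is at most twice the product of their sizes. Adding
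one step multiplies the size by $O(1)$.

\begin{lemma}\label{l.linear}
Let $E$ be large and $\eps\le R\le E^{-10}$. Suppose that $[0,t]$ has size at most $E$
at $x$. For $y\in B(x,R)$ and $i,j\in[0,t]$ we have, in the charts centered on the
orbit of $x$,
\[
\|Df^{j-i}(f^iy)-Df^{j-i}(f^ix)\|=O(E^6R).
\]
Moreover, $f^j$ is $O(E)$-bi-Lipschitz on $B(x,R)$, and the sizes at $x$ and at $y$ of
any subinterval agree up to a factor $2$.
\end{lemma}

\begin{proof}
Put $\sA_j=Df^j(x)$. We show by induction that $\sA_j^{-1}Df^j(y)=I+O(E^4R)$ on the
ball. If this holds for the indices $i<j$, then $f^iy$ is $O(ER)$-close to $f^ix$, so
$\Delta_i=Df(f^iy)-Df(f^ix)=O(ER)$. Now $\sA_j^{-1}Df^j(y)$ is the product of at most
$E$ matrices $I+\sA_{i+1}^{-1}\Delta_i\sA_i=I+O(E^3R)$. This completes the induction,
and all the assertions follow.
\end{proof}

\subsection{Boxes and layers}

\begin{definition}\label{d.box}
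A \emph{box of gain $J$} is an open ellipsoid $\Omega\subset\R^d$ with the following
data. First, diagonal matrices $\Lambda^-,\Lambda^+$ with $\det\Lambda^\pm=J$ and
$\min(\Lambda^-_i,\Lambda^+_i)=1$ for every $i$. Second, smooth volume-preserving
embeddings $\psi^\pm\colon\Omega\to\R^d$ such that, with $|w|_\pm=|\Lambda^\pm w|$ and
$\ell=J^{-1/d}$,
\[
\tfrac12\ell|y-y'|_\pm\le|\psi^\pm y-\psi^\pm y'|\le2\ell|y-y'|_\pm .
\]
\end{definition}

Let $B^\pm(y,s)$ be the ball for the norm $|\cdot|_\pm$. It is contained in $B(y,s)$
and has volume $Cs^d/J$. Since $\prod_i\max(\Lambda_i^-,\Lambda_i^+)=J^2$, we have
\begin{equation}\label{e.cross}
|B^-(y,s)\cap B^+(y',s)|\le Cs^d/J^2 .
\end{equation}
If $|y-y'|\le s/4$, the intersection also has volume at least $cs^d/J^2$. Indeed, write
$y'-y=w^-+w^+$ with $w^\pm$ orthogonal and $\Lambda^\pm w^\pm=w^\pm$. Then the
intersection contains $y+w^-+\big(B^-(0,s/2)\cap B^+(0,s/2)\big)$.

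If $B(y,3s)\subset\Omega$, the \emph{$\pm$-block} of center $y$ and radius $s$ is the
preimage under $\psi^\pm$ of the ball $B(\psi^\pm y,\ell s)$. It lies in $B^\pm(y,2s)$.
Kicks in a block, and its core, are defined by pulling back through $\psi^\pm$. The core
contains $B^\pm(y,s/8)$. A \emph{$\pm$-layer} is a product of kicks in pairwise disjoint
$\pm$-blocks.

\subsection{Four known inequalities}\label{ss.known}

\begin{itemize}
\item[(I1)] \emph{Weighted Poincar\'e inequality} \cite{BS}. If $W$ is convex and open,
$B(y,\eta)\subset W\subset B(y,8\eta)$, and $u$ is locally Lipschitz, then
\[
\inf_{z\in\R}\int_W|u-z|^2\le C\int_W\dist(x,\partial W)^2|\nabla u|^2 .
\]
The constant is uniform because, after rescaling, $W$ is $C$-bi-Lipschitz equivalent to
the unit ball.
\end{itemize}
For symmetric weights $w_{ij}\ge0$ on $\{1,\dots,n\}$, put
$w(S)=\sum_{i\in S,\,j\notin S}w_{ij}$. A \emph{cut} is a nonempty proper subset $S$.
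\begin{itemize}
\item[(I2)] \emph{Cheeger's inequality} \cite{Ch}. If $\sum_jw_{ij}\le Cv$ for all $i$,
and $w(S)\ge\chi v\,\#S$ whenever $\#S\le n/2$, then
$\sum w_{ij}(z_i-z_j)^2\ge c\chi^2v\sum(z_i-\bar z)^2$, where $\bar z$ is the average of
the $z_i$.
\item[(I3)] \emph{Counting cuts} \cite{KS}. If $w(S)\ge w_0>0$ for all cuts and $m\ge1$ is
an integer, then at most $2n^{2m}$ cuts satisfy $w(S)\le mw_0$.
\item[(I4)] \emph{Self-bounding functions} \cite{MR}. Let $Z\ge0$ be a function of
finitely many independent variables. Suppose that $Z_i$ does not depend on the $i$-th
variable, $0\le Z-Z_i\le b$, and $\sum_i(Z-Z_i)\le mZ$ with $m\ge1$. Then
$Z\ge\E Z/2$ with probability at least $1-\exp(-c\,\E Z/(mb))$.
\end{itemize}

\section{Proof of Theorem \ref{t.ergodic}}\label{s.baire}

Let $\alpha_d=c_0/(c_0+C_0)$ and $\alpha<\alpha_d$. By interpolation, the maps $h$ of
Theorem~\ref{t.break} satisfy
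$\|h-\id\|_{C^{1+\alpha}}=O(D^{-c_0(1-\alpha)+C_0\alpha})$. Hence $f_0\circ h\to f_0$ in
$C^{1+\alpha}$ as $D\to\infty$.

Let $\Pi_f$ be the orthogonal projection of $L^2(M)$ onto the $f$-invariant functions,
and let $S^f_n\phi=\frac1n\sum_{j<n}\phi\circ f^j$. Then
\begin{equation}\label{e.pyth}
\|S_n^f\phi-\Pi_f\phi\|_2^2=\|S^f_n\phi\|_2^2-\|\Pi_f\phi\|_2^2 .
\end{equation}
By the ergodic theorem, $\|\Pi_f\phi\|_2=\inf_n\|S_n^f\phi\|_2$. For continuous $\phi$
this is an upper semicontinuous function of $f$. Let $\mathcal R$ be the residual set of
common continuity points, as $\phi$ ranges over a countable family of continuous
functions that is dense in $L^2$.

For $f\in\mathcal R$ and such a $\phi$, \eqref{e.pyth} gives
\[
\limsup_{g\to f}\|\Pi_g\phi-\Pi_f\phi\|_2\le2\|S_n^f\phi-\Pi_f\phi\|_2
\quad\text{for every }n .
\]
So $\Pi_g\to\Pi_f$ strongly as $g\to f$. Suppose that $f$ has an invariant set $A_0$ with
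$0<|A_0|<1$. The set $A_g=\{\Pi_g1_{A_0}>1/2\}$ is $g$-invariant, and
$|A_g\triangle A_0|\to0$ as $g\to f$. Smooth maps are dense and $\epsilon_0$ does not
depend on $f_0$, so this contradicts Theorem~\ref{t.break}. Thus every $f\in\mathcal R$
is ergodic. Since $h$ is admissible, the argument also applies to Hamiltonian
diffeomorphisms. \qed

\section{Breaking invariant sets: proof of Theorem \ref{t.break}}\label{s.break}

We first make close returns rare. Let $\mathcal B(E,r)$ be the set of points $x$ for
which there is $q\ge1$ such that $[0,q]$ has size at most $E$ at $x$ and
$\dist(f^qx,x)\le r$.

\begin{proposition}\label{p.returns}
Let $\nu$ be large in terms of $d$. For $E$ large, put $r=E^{-\nu}$ and
$\eps=r^{0.055}$. There is an admissible $h_1$ with $\|h_1-\id\|_{C^1}=O(\eps)$ and
$\|h_1\|_{C^2}\le1/r$ such that, for $f=f_0\circ h_1$,
\[
|\mathcal B(E,r)|\le r^{1.05}.
\]
\end{proposition}

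The point is that the exponent exceeds $1$, so that most segments miss this set.

\begin{proof}
Put $\rho=r^{0.55}$. Cover $M$ by the cores of chart balls whose diameters are
comparable to $\rho$ and at most $\rho$. We may require that each point lies in the
inner half of some core, and that the balls split into $O(1)$ disjoint families. Let
$h_1$ be the composition, family by family, of independent random kicks of strength
$\eps=\rho^{0.1}$. The bounds on its norms hold for every realization.

A \emph{return} of $x$ is a time $q\ge1$ such that $[0,q]$ has size at most $E$ and
$\dist(f^qx,x)\le10\rho$. We read $\sA=Df^q(x)$ in the chart at $x$. The return is
\emph{parabolic} if $\|(\sA-I)^2\|\le E^{-10}$.

\smallskip
\emph{Points with a non-parabolic return.} Let $\varsigma$ be the second largest singular
value of $\sA-I$. Write $\sA-I=\sN+O(\varsigma)$ with $\sN$ of rank at most one. From
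$\det\sA=1$ we get $\tr\sN=O(\varsigma E^{d-1})$. Since $\sN^2=(\tr\sN)\sN$, it follows
that $(\sA-I)^2=O(\varsigma E^d)$. So $\varsigma\ge E^{-d-12}$ for a non-parabolic return.

Apply Lemma~\ref{l.linear} with $R=E^{-d-20}$. On $B(x,R)$, the map $f^q-\id$ multiplies
distances by at least $\varsigma/2$ along the planes parallel to the top two singular
directions. So in each such plane the set $\{\dist(f^qy,y)\le10\rho\}$ has diameter
$O(\rho/\varsigma)$. Cover $M$ by $O(R^{-d})$ balls of radius $R/2$ and sum over
$q\le E$. We find that the points with a non-parabolic return have volume at most
$E^C\rho^2=E^Cr^{1.1}$.

\smallskip
\emph{Points with only parabolic returns.} Let $x\in\mathcal B(E,r)$ be such a point. Let
$q'$ be a return with $\dist(f^{q'}x,x)\le r$, and let $q\le q'$ be the first return. We
claim that
\begin{equation}\label{e.first}
\dist(f^qx,x)\le E^6r .
\end{equation}
Take $x$ as the origin, and put $e=f^q(0)$ and $\sN=\sA-I$. The binomial formula gives
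$\sA^j=I+j\sN+O(E^{-6})$ for $j\le E$. Hence
\[
\frac1{q'}\sum_{j<q'}\sA^j=I+\frac{q'-1}2\,\sN+O(E^{-6}).
\]
Multiplying by $I-\frac{q'-1}2\sN$ gives $I+O(E^{-4})$. So the sum has an inverse of norm
$O(E^2)$.

By Lemma~\ref{l.linear}, $f^q(z)=e+\sA z+O(E^6\eps|z|)$ for $|z|\le\eps$. Iterating this
$q'$ times,
\[
f^{qq'}(0)=\sum_{j<q'}\sA^je+O(E^{12}\eps|e|).
\]
Thus $|e|=O(E^2|f^{qq'}(0)|)$. The return $q'$ is also parabolic, so iterating $f^{q'}$ in
the same way gives $|f^{qq'}(0)|=O(E^3r)$. This proves \eqref{e.first}.

Now fix $x$ and $q$. We bound the probability that the points $f^jx$, $0<j<q$, stay outside
$B(x,10\rho)$ and that \eqref{e.first} holds. Condition on all the kicks except one whose
core contains $x$ in its inner half. That kick produces a point with density
$O((\eps\rho)^{-d})$. On our event it does not act again before time $q$. So $f^qx$ is the
image of this point under a fixed volume-preserving map, and the probability is
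\[
O\big((E^6r/\eps\rho)^d\big)=O(E^{6d}r^{0.395d}).
\]

Since $d\ge3$, we conclude that $\E|\mathcal B(E,r)|\le E^Cr^{1.1}$. This is at most
$r^{1.05}$ if $\nu$ is large.
\end{proof}

The next proposition is the heart of the paper. It involves no assumption on the
regularity of $F$.

\begin{proposition}\label{p.mix}
For every $\nu_1\ge1$ there are $\kappa\in(0,1)$, $\nu_2$ and $m_0$, depending only on
$\nu_1$ and $d$, with the following property. Let $G$ be large, $K=G^\kappa$ and
$\eta=G^{-\nu_1}$. Let $X$ be a finite disjoint union of boxes of gain at least $G$, with
$|X|\le1$, and let $F$ be a volume-preserving bijection of $X$, modulo null sets. Assume
that:
\begin{itemize}
\item[a)] every box is a union of balls of radius $\eta$;
\item[b)] $|Y\setminus F^{-1}Y|\ge\eta$ for every nonempty union of boxes $Y\neq X$.
\end{itemize}
Let $\varphi\colon X\to\R$ satisfy $\int\varphi=0$, $\|\varphi\|_1\le2$ and
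$|\varphi|\le1/\eta$. Then there is a map $H$, obtained by applying at most $m_0$ finite
$-$-layers and then at most $m_0$ finite $+$-layers, such that
\[
\Big|\int_A\varphi\,\Big|=o(1)\quad\text{uniformly over all $(H\circ F)$-invariant sets }A .
\]
All the kicks have strength $1/K$ and radius in $[G^{-\nu_2},\eta]$.
\end{proposition}

Its proof is given in Section~\ref{s.mix}. The rest of this section builds the boxes to
which it is applied.

By connectedness there is an open cube $U$, relatively compact in a chart, such that
$|U\cap A_0|$ and $|U\setminus A_0|$ both exceed some $2u>0$. Put $\epsilon_1=c_1u$ and
$\epsilon_0=c_1\epsilon_1u$, where $c_1>0$ is small in terms of $d$. Put
\[
N=D^7,\quad E_0=N^{10},\quad E=E_0^3,\quad r=E^{-\nu},\quad r_1=r/E^3,\quad
r_2=r_1/E^2,\quad r_3=r_2^{10d},
\]
with $\nu$ large in terms of $d$. Let $f=f_0\circ h_1$ be given by
Proposition~\ref{p.returns}. From now on Lemma~\ref{l.linear} is used with $R=\eps$.

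If $f$ has no invariant set within $\epsilon_0$ of $A_0$, we take $h=h_1$. So we assume
that there is an $f$-invariant set $A$ with $|A\triangle A_0|\le\epsilon_0$.

A point is \emph{good} if it is not in $\mathcal B(E/2,r/2)$. By Lemma~\ref{l.linear},
\begin{equation}\label{e.bad}
x\text{ not good}\ \Longrightarrow\ B(x,r/E^2)\subset\mathcal B(E,r).
\end{equation}

\begin{lemma}\label{l.columns}
There are two finite families of balls $B\subset U$ of radius $r_2$, and integers $L_B$,
such that:
\begin{itemize}
\item[a)] the sets $f^j(2B)$, $0\le j\le L_B$, are pairwise disjoint, as $B$ ranges over
both families;
\item[b)] the size of $[0,L_B]$ at each point of $2B$ lies between $E_0/2$ and $O(E_0)$;
\item[c)] the union $\Gamma_i$ of the columns $\bigcup_{0\le j<L_B}f^jB$ over the $i$-th
family satisfies $|\Gamma_i|\ge cu$, and
$|\Gamma_1\setminus A|+|\Gamma_2\cap A|\le C\epsilon_1$.
\end{itemize}
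\end{lemma}

\begin{proof}
Consider the cubes $Q\subset U$ of a grid of mesh $r_1$ whose center is good. Say that $Q$
has type 1 if $|2Q\setminus A|\le\epsilon_1|2Q|$, and type 2 if
$|2Q\cap A|\le\epsilon_1|2Q|$. The cubes of each type have total volume at least $u$ when
$D$ is large. This follows from the density theorem applied to $A_0$, because the cubes
with $|2Q\cap(A\triangle A_0)|\ge\epsilon_1|2Q|/2$ have volume at most
$C\epsilon_0/\epsilon_1$, and those with a non-good center have volume $o(1)$ by
\eqref{e.bad}.

Let $L_Q$ be the least $L$ such that $[0,L]$ has size at least $E_0$ at the center of $Q$.
The center is good, so $f^j(2Q)\cap2Q=\emptyset$ for $0<j\le L_Q$. In each $Q$ choose balls
of radius $r_2$, with disjoint doubles contained in $Q$, whose total volume is at least
$c|Q|$. Put $L_B=L_Q$ for these balls. Then b) holds.

Examine the cubes of both types in order of decreasing $L_Q$. A ball $B$ of $Q$ is
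\emph{blocked} if $2B\subset f^t(2Q')$ for some previously selected cube $Q'$ and some
$0<|t|\le L_{Q'}$. Select $Q$ if at most half of its balls are blocked, and in that case
keep its unblocked balls. The kept balls of type $i$ form the $i$-th family.

To prove a), suppose that $f^j(2B)$ meets $f^{j'}(2B')$, where $B\subset Q$,
$B'\subset Q'$, and $Q'$ was selected no later than $Q$. If $j=j'$, then $B=B'$. If
$j\ne j'$, then $Q\ne Q'$, and there are two cases. If $j>j'$, the set $f^{j-j'}(2B)$ meets
$Q'$ and has diameter $O(Er_2)$, so it lies in $2Q'$. If $j<j'$, the ball $2B$ meets
$f^{j'-j}Q'$, so it lies in $f^{j'-j}(2Q')$. In both cases $B$ is blocked, which is a
contradiction.

Let $m_i=\sum L_Q|Q|$, summed over the selected cubes of type $i$. Then
$cm_i\le|\Gamma_i|\le1$. Since $A$ is invariant,
$|\Gamma_1\setminus A|+|\Gamma_2\cap A|\le C\epsilon_1$. The blocked balls of an unselected
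cube $Q$ of type 1 meet $A$ in volume at least $c|Q|$. On the other hand, all blocked balls
together meet $A$ in volume at most
\[
\sum_{Q'\text{ selected}}2L_{Q'}|2Q'\cap A|\le C(m_1+\epsilon_1m_2).
\]
Hence $u\le C(m_1+\epsilon_1)$, and so $m_1\ge cu$. The same argument applies to $m_2$.
\end{proof}

A \emph{window} for a ball $B$ with center $x$ is an interval $[s,t]$ with $0\le s<t\le s+N$,
such that $\|Df^{j-i}(f^ix)\|=O(D)$ for $i,j\in[s,t]$, and which is of one of two kinds:
\begin{itemize}
\item \emph{hyperbolic}: $Df^{t-s}(f^sx)$ or its inverse has norm at least $D$;
\item \emph{long}: $t-s=N$.
\end{itemize}
Its \emph{tower} is formed by the \emph{levels} $f^jB$, $s\le j\le t$. A window has size at
most $N$. Every interval of size at least $N$ contains a window: among its first $N$ steps
take a minimal subinterval along which the derivative or its inverse has norm at least $D$,
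and if there is none take these $N$ steps.

For each ball of Lemma~\ref{l.columns} we fix a window inside an initial interval of size
$O(N)$. We call these balls \emph{regions}.

\begin{lemma}\label{l.links}
After discarding regions whose columns have total volume $o(1)$, there are finitely many
balls of radius $r_3$, called links, with windows contained in initial intervals of size at
most $E/2$, such that:
\begin{itemize}
\item[a)] all the levels of the towers of the regions and links are pairwise disjoint;
\item[b)] any two regions or links are joined by a chain of regions and links in which
consecutive balls intersect in volume at least $cr_3^d$;
\item[c)] the towers of the links have total volume $o(1/E)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Segments.} Choose a region $B_*$ at random, with probability proportional to the volume
of its column. For each other region $B$, choose independently a uniform point of $\frac12B$
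and a uniform point of $\frac12B_*$, and join them by a segment in $U$.

If $B$ is also drawn with probability proportional to the volume of its column, the two
endpoints are independent and have densities $O(E)$. So the point of the segment with any
given parameter in $[0,1]$ has density $O(E)$. By \eqref{e.bad}, the probability that the
segment contains a non-good point is
\[
O\big(E\cdot E^2r^{-1}\cdot r^{1.05}\big)=o(1).
\]
We fix $B_*$ so that the columns whose segments contain a non-good point have expected volume
$o(1)$.

We claim that, with probability $1-o(1)$, the following holds. Let $x$ be a good point of a
segment, let $x'$ be a point of a segment, and let $[0,j]$ have size at most $E/2$ at $x$.
Then
\begin{equation}\label{e.general}
\dist(f^jx,x')\le E^2r_3\ \Longrightarrow\ j=0\text{ and the two segments coincide}.
\end{equation}
To see this, round the parameters of $x$ and $x'$ to multiples of $r_3$. This replaces
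$E^2r_3$ by at most $2E^2r_3$. If the segments are different, the two points are independent
with densities $O(r_2^{-d})$. If they coincide and $j\ge1$, then $\dist(x,x')\ge r/4$ because
$x$ is good. So the parameters differ by at least $r/O(1)$, and the pair has joint density
$O(r_2^{-2d}r^{-d})$. There are $O(r_2^{-2d}r_3^{-2}E)$ choices of segments, parameters and
$j$. Hence \eqref{e.general} fails with probability
$O(r_2^{-5d}E^{2d+1}r_3^{d-2})$, which is $o(1)$ because $d\ge3$.

Fix segments for which \eqref{e.general} holds and the columns whose segments contain a
non-good point have volume $o(1)$. Discard these regions and their segments. On each
remaining segment put the centers of the links, from one endpoint to the other, with
spacing between $1.1r_3$ and $1.5r_3$. This gives b). There are $O(r_2^{-d}r_3^{-1})$ links,
so c) holds for any choice of windows.

\smallskip
\emph{Windows.} Let $B$ be a link. We first find an interval $I$ of size at least $N^8$,
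contained in an initial interval of size at most $E/2$, such that $f^jB$ misses the towers of
the regions for $j\in I$.

Let $[0,L]$ be the first initial interval of size at least $E_0$. If it has the required
property, we take it. Otherwise $f^jB$ meets a level $f^iB'$ of the tower of a region, for
some $j\le L$. Then $f^jB\subset f^i(2B')$, so the next iterates of $B$ follow the column of
$2B'$. Let $I$ be the set of times spent in this column after the window of $B'$. Its size is
at least $E_0/O(N)$, and it lies in an initial interval of size $O(E_0^2)$. It has the
required property by Lemma~\ref{l.columns}a).

We now choose the windows in order along each segment. Removing from $I$ the window of the
preceding link leaves an interval of size at least $N$, and we take a window inside it. By
\eqref{e.general}, levels $f^jB$ and $f^{j'}B'$ of two links can meet only if $j=j'$ and the
links are equal or consecutive. Consecutive links have disjoint windows, so a) holds.
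\end{proof}

\begin{proof}[Proof of Theorem \ref{t.break}]
\emph{The boxes.} Let $B$ be a region or a link, with center $x$ and window $[s,t]$. In the
hyperbolic case put $\sA=Df^{t-s}(f^sx)$, read in the charts. In the long case let $\sA$ be a
diagonal matrix preserving the standard form, with eigenvalues $D$, $D^{-1}$ and $1$. Write
$\sA=\mathsf U\Sigma\mathsf V$, with $\mathsf U,\mathsf V$ orthogonal and $\Sigma$ positive
diagonal. Put
\[
\Lambda^-=\max(I,\Sigma^{-1}),\qquad\Lambda^+=\max(I,\Sigma).
\]
These have the same determinant $J$, and $J\ge G:=\sqrt D$.

Let $\iota$ be the affine map with $\iota(0)=x$ and linear part
$\ell\,Df^s(x)^{-1}\mathsf V^{-1}\Lambda^-$, where $\ell=J^{-1/d}$. It preserves volume. Put
$\Omega=\iota^{-1}B$ and $\psi^-=f^s\circ\iota$. Put $\psi^+=f^t\circ\iota$ in the hyperbolic
case and $\psi^+=\sA\circ\psi^-$ in the long case. By Lemma~\ref{l.linear}, the derivatives
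$D\psi^-$ and $D\psi^+$ are within $E^C\eps\le\ell/2$ of $\ell\mathsf V^{-1}\Lambda^-$ and
$\ell\mathsf U\Lambda^+$. So $\Omega$ is a box of gain $J$. Its semi-axes lie between $D^{-C}$
and $D^C$.

Let $X$ be the disjoint union of these boxes, identified with the bottom levels of the towers
by the maps $f^s\circ\iota$. Let $F$ be the first return map of $f$ to $X$. Suppose that a
union of boxes $Y$ contains exactly one of two boxes whose balls intersect in volume at least
$cr_3^d$. Each point of the intersection passes through both boxes within time $E$, so
$|Y\setminus F^{-1}Y|\ge cr_3^d/E$. By Lemma~\ref{l.links}b), such a pair exists whenever
$\emptyset\ne Y\ne X$.

Let $\Gamma_1,\Gamma_2$ now denote the unions of the remaining columns. On the box of a region
$B$ put $\varphi=L_B/|\Gamma_1|$ or $\varphi=-L_B/|\Gamma_2|$, according to its family. On the
boxes of the links put $\varphi=0$. The hypotheses of Proposition~\ref{p.mix} hold with some
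$\nu_1$ that depends only on $d$. Let $H$ be the map it provides.

\smallskip
\emph{The perturbation.} We define an admissible $h_2$, supported in the towers and preserving
each level, such that $g=f\circ h_2$ satisfies
\begin{equation}\label{e.realize}
g^{t-s+1}\circ f^s\circ\iota=f^{t+1}\circ\iota\circ H\quad\text{on each box.}
\end{equation}

In a hyperbolic tower we perform the $-$-layers on the bottom level and the $+$-layers on the
top level. There they consist of ordinary kicks in the charts, so
$\|h_2-\id\|_{C^1}=O(1/K)$.

In a long tower, read $H$ on the bottom level. It is a composition of at most $4m_0$ time-one
maps of $\omega$-preserving fields, each with derivative $O(D^2)$. Cut each of them into
$\lceil D^6\rceil$ equal time steps. There are fewer than $N$ steps in all, and we perform
them on successive levels, conjugating by the appropriate iterate of $f$. By
Lemma~\ref{l.linear} and the definition of a window, each conjugate is $O(D^{-2})$-close to
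the identity in $C^1$.

All the radii are at least $D^{-C}$. Along a window, the iterates of $f$ and their inverses
have $C^2$ norm at most $D^C$, by the chain rule. Hence $h=h_1\circ h_2$ satisfies the bounds
of Theorem~\ref{t.break}, with exponents that depend only on $d$.

\smallskip
\emph{Conclusion.} Let $A'$ be invariant under $g=f_0\circ h$. Let $\hat A\subset X$ consist,
in each box, of the points $y$ such that $f^{t+1}(\iota y)\in A'$. By \eqref{e.realize}, $\hat A$
is $(H\circ F)$-invariant.

Let $B$ be a region, with box $\Omega$. For $0\le j<L_B$, the volumes of $A'\cap f^jB$ and
$A'\cap f^{j+1}B$ differ by at most twice the volume of the part of $f^jB$ lying in towers of
links. So Lemma~\ref{l.links}c) gives $|A'\cap\Gamma_i|=\sum_BL_B|\hat A\cap\Omega|+o(1)$, where
the sum is over the $i$-th family. Therefore
\[
\frac{|A'\cap\Gamma_1|}{|\Gamma_1|}-\frac{|A'\cap\Gamma_2|}{|\Gamma_2|}
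=\int_{\hat A}\varphi+o(1)=o(1).
\]
If $|A'\triangle A_0|\le\epsilon_0$, then $|A'\triangle A|\le2\epsilon_0$. By
Lemma~\ref{l.columns}c), the left side is then at least $1-C(\epsilon_1+\epsilon_0)/u\ge1/2$.
This is impossible for large $D$.
\end{proof}

\section{Properties of random layers}\label{s.random}

In this section $X$ is a finite disjoint union of boxes of gain at least $G$, with $|X|\le1$.
Each box is a union of balls of radius $\eta$, and $F$ is a volume-preserving bijection of $X$.
We put
\[
p=G^{-1/10},\qquad k=\lceil p^{-2}\rceil,\qquad\theta=\eta^{10d}.
\]
We assume that $G^{-\nu'}\le\eta\le G^{-1}$ for a fixed $\nu'$, that $K$ is a fixed positive
power of $G$ with $K\le p^{-1/(100d)}$, and that $G$ is large.

\subsection{Sites}

Choose a maximal family of disjoint balls $B(y_i,\eta)\subset X$, $1\le i\le n$, and let $v$ be
their common volume. Every point lies within $3\eta$ of a \emph{site} $y_i$ of its own box. Let
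$C_i$ be the Voronoi cell of $y_i$ in its box $\Omega$, and let $W_i=\Omega\cap B(y_i,8\eta)$.
Two distinct sites are \emph{neighbors} if they lie in the same box at distance at most $7\eta$.
For $i\ne j$ define
\[
w_{ij}=\tfrac12\big(|C_i\cap F^{-1}C_j|+|C_j\cap F^{-1}C_i|\big)
+v\cdot1_{\{y_i,\,y_j\text{ neighbors}\}} .
\]
Then $\sum_jw_{ij}\le Cv$. The \emph{targets} are the balls $X_i'=B(y_i,p^{1/d}\eta)$, of volume
$v'=pv$. We put $X'=\bigcup_iX_i'$ and $X'_S=\bigcup_{i\in S}X'_i$.

\subsection{Frozen and refreshed paths}

On each box let $\delta(y)=10^{-3}\min(\eta,\dist(y,\partial\Omega))$. For each sign, choose a
maximal family of points $y$ such that the balls $B^\pm(y,\delta(y)/100)$ are disjoint. Attach to
each of them the $\pm$-block of radius $\delta(y)$. The balls $B^\pm(y,\delta(y)/40)$ cover $X$,
and each block meets at most $C$ others of the same sign. So the blocks of each sign split into
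at most $C$ disjoint families.

Put independent random kicks of strength $1/K$ in all the blocks. Let $H^\pm$ be the composition
of the resulting $\pm$-layers. Let $\hat H^\pm$ be defined in the same way, using only the
finitely many blocks of radius at least $\theta$.

For every $x$ there is a block whose core contains the image of $x$ under the preceding layers,
whatever these are. The subsequent layers preserve volume. Hence
\begin{equation}\label{e.spread}
|H^\pm x-x|_\pm\le C\delta(x)/K,\qquad
H^\pm x\text{ has density at most }CK^dJ\delta(x)^{-d}.
\end{equation}
The same holds for $(H^\pm)^{-1}$.

A \emph{path} is a piece of a sequence $\dots,a_t,x_t,b_t,a_{t+1},\dots$ with
\[
x_t=H^-(a_t),\qquad b_t=H^+(x_t),\qquad a_{t+1}=F(b_t).
\]
In a \emph{refreshed} path, independent copies of $H^\pm$ are used for each $t$. In a
\emph{frozen} path, the same maps $\hat H^\pm$ are used for all $t$. The refreshed path is a
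Markov chain for which volume is stationary, and $\Pm$ denotes its stationary law, of total mass
$|X|$. Its time reversal is of the same kind, with the signs exchanged.

For $t\neq t'$, the points $a_t,a_{t'}$ \emph{collide} if they lie in the same box and
\[
|a_t-a_{t'}|_-\le10\max(\delta(a_t),\delta(a_{t'})).
\]
Collisions of $b_t,b_{t'}$ are defined in the same way, with $|\cdot|_+$. A path is
\emph{regular} if it has no collision and $\delta\ge2\theta$ at all its points.

Along a regular path, each application of $H^\pm$ involves only blocks of radius at least
$\theta$, and none of them is within reach of another application. By conditioning one step at a
time we obtain the following principle.
\begin{equation}\label{e.same}
\parbox{0.85\textwidth}{Starting from any given point, forward or backward, the frozen path
(averaged over $\hat H^\pm$) and the refreshed path give the same probability to each set of
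regular paths.}
\end{equation}

\begin{lemma}\label{l.collision}
Let $t<t'$, and let $(z,z')$ be $(a_t,a_{t'})$ or $(b_t,b_{t'})$. Given the refreshed path up to
$z$, or given the path from $z'$ onward, the probability that $z$ and $z'$ collide is at most
$\beta:=CK^{2d}/G$.
\end{lemma}

\begin{proof}
By time reversal it suffices to condition on the path up to $z$. Write $\delta=\delta(z)$.

Suppose that $z=a_t$. By \eqref{e.spread} and \eqref{e.cross}, the density of $b_t$ is at most
\[
(CK^dJ\delta^{-d})^2\cdot C\delta^d/J^2=CK^{2d}\delta^{-d}.
\]
Later steps preserve volume, so the density of $a_{t'}$ has the same bound. A collision requires
$a_{t'}\in B^-(z,11\delta)$, and this set has volume $C\delta^d/J$.

Suppose that $z=b_t$, and condition further on the path up to $a_{t'}$. A collision requires
$\delta(a_{t'})$ to be comparable to $\delta$, and
$x_{t'}\in B^+(z,12\delta)\cap B^-(a_{t'},12\delta)$. By \eqref{e.spread} and \eqref{e.cross},
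this has probability at most $CK^d/J$.
\end{proof}

\subsection{The energy}

Let $P^\pm u=\E(u\circ H^\pm)$ and $Uu=u\circ F$. The transition operator of the refreshed chain
$(x_t)$ is $T=P^+UP^-$. We put
\[
\en(u)=\langle u,u-Tu\rangle=\tfrac12\int|u(x_1)-u(x_0)|^2\,d\Pm .
\]

\begin{lemma}\label{l.energy}
For every $u\in L^2(X)$ there are numbers $z_i$ such that
\[
\sum_i\int_{W_i}|u-z_i|^2+\sum_{i,j}w_{ij}(z_i-z_j)^2\le CK^2\en(u).
\]
\end{lemma}

\begin{proof}
Given $b_0$, the points $x_0$ and $x_1$ are independent. Therefore
\[
2\en(u)=\big(\|u\|^2-\|(P^+)^*u\|^2\big)+\big(\|u\|^2-\|P^-u\|^2\big)
+\|(P^+)^*u-UP^-u\|^2 .
\]
Each of $(P^+)^*$ and $P^-$ is a product of at most $C$ operators $P_m$, one for each layer, and
$0\le P_m\le I$. Put $u_0=u$ and $u_m=P_mu_{m-1}$. Then
\[
\|u_{m-1}-u_m\|^2\le\langle u_{m-1},(I-P_m)u_{m-1}\rangle\le\|u_{m-1}\|^2-\|u_m\|^2 .
\]
Summing, we get $\|u-u_m\|^2\le C\en(u)$ for every $m$. Consequently
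\begin{equation}\label{e.layers}
\langle u,(I-P_m)u\rangle\le C\en(u),\qquad\|u-u\circ F\|^2\le C\en(u).
\end{equation}

Let $s(x)=c_2\delta(x)/K$, with $c_2$ small in terms of $d$. Every $x$ lies in the core of a
block of each sign. The kick of that block has transition density at least $cK^dJ\delta(x)^{-d}$
on $B^\pm(x,10s(x))$. So \eqref{e.layers} gives
\begin{equation}\label{e.pm}
\int_X\frac1{|B^\pm(x,10s)|}\int_{B^\pm(x,10s)}|u(x')-u(x)|^2\,dx'\,dx\le C\en(u),
\end{equation}
where $s=s(x)$. Let $e^\pm$ be independent and uniform in $B^\pm(0,4s)$. By the lower bound that
follows \eqref{e.cross}, the sum $e^-+e^+$ has density at least $cs^{-d}$ on $B(0,s)$. If $x$ is
distributed according to volume, then $x+e^-$ has density at most $C$. Applying \eqref{e.pm} to
the two steps from $x$ to $x+e^-$ and then to $x+e^-+e^+$, we obtain
\[
\int_Xs^{-d}\int_{B(x,s)}|u(x')-u(x)|^2\,dx'\,dx\le C\en(u).
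\]

Let $\tilde u(x)$ be the average of $u$ against a standard mollifier of radius $s(x)$ centered at
$x$. Since $s$ is $1$-Lipschitz, the last inequality gives
\[
\|u-\tilde u\|^2\le C\en(u),\qquad\int\delta^2|\nabla\tilde u|^2\le CK^2\en(u).
\]
The sets $W_i$ have bounded overlap, and $\dist(x,\partial W_i)\le C\delta(x)$. So (I1), applied
to $\tilde u$, provides numbers $z_i$ for which the first sum of the lemma is at most
$CK^2\en(u)$.

If $y_i,y_j$ are neighbors, then $B(y_i,\eta)\subset W_i\cap W_j$. This bounds the part of the
second sum that comes from neighbors. The remaining part equals $\|z-z\circ F\|^2$, where $z=z_i$
on $C_i$. It is at most $3\|u-u\circ F\|^2+6\|u-z\|^2$, and we conclude by \eqref{e.layers}.
\end{proof}

\begin{lemma}\label{l.tail}
The set of paths $a_0,x_0,\dots,x_k,b_k$ that contain a point with $\delta<2\theta$, or such that
none of $x_1,\dots,x_{k-1}$ lies in $X'$, has $\Pm$-measure at most $\eta^{8d}$.
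\end{lemma}

\begin{proof}
Each box is convex and contains a ball of radius $\eta$. So $|\{\delta<2\theta\}|\le C\theta/\eta$,
and the first event has measure at most $Ck\theta/\eta$.

Suppose that $u$ vanishes on $X'$. Then $pvz_i^2\le\int_{W_i}|u-z_i|^2$, so
Lemma~\ref{l.energy} gives $\|u\|^2\le CK^2p^{-1}\en(u)$. On such functions, the operator
$T_0=1_{X\setminus X'}T$ therefore satisfies
\[
\big\|\tfrac12(u+T_0u)\big\|^2\le\tfrac12\|u\|^2+\tfrac12\langle u,Tu\rangle
\le(1-cp/K^2)\|u\|^2 .
\]
The survival probabilities $u_j=T_0^j1_{X\setminus X'}$ decrease with $j$. Hence
$u_j\le(\frac{I+T_0}2)^ju_0$. The second event has measure
$\|u_{k-2}\|_1\le\exp(-c/(pK^2))$, which is smaller than any power of $G$.
\end{proof}

A \emph{run} is a path $x_0,\dots,x_\tau$ with $x_0\in X'$, where $\tau\ge1$ is the first time that
$x_\tau\in X'$. For a cut $S$, a run is \emph{crossing} if $x_0\in X'_S$ and $x_\tau\notin X'_S$.
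Let $\Phi(S)$ be the $\Pm$-measure of the crossing runs.

\begin{lemma}\label{l.flux}
For every cut, $\Phi(S)\ge cK^{-2}p\,w(S)$. If $w(S)\ge\chi v\,\#S$ whenever $\#S\le n/2$, then for
such cuts
\[
\Phi(S)\ge cK^{-2}\min(1,\chi/\sqrt p)\,v'\,\#S .
\]
\end{lemma}

\begin{proof}
Let $u(x)$ be the probability that the first visit to $X'$ of the refreshed chain started at $x$,
counting time $0$, is in $X'_S$. Then $Tu=u$ outside $X'$, and $u=1_S(i)$ on $X'_i$. So
$\en(u)=\int_{X'_S}(1-Tu)=\Phi(S)$. By Lemma~\ref{l.energy}, $\Phi(S)\ge cK^{-2}\mathcal C$, where
\[
\mathcal C=pv\sum_i(z_i-1_S(i))^2+\sum_{i,j}w_{ij}(z_i-z_j)^2 .
\]
The triangle inequality and $\sum_jw_{ij}\le Cv$ give $w(S)\le C\mathcal C/p$. This is the first
assertion.

For the second, let $S_*=\{i:|z_i-1_S(i)|\ge1/4\}$. Then $\#S_*\le16\,\mathcal C/(pv)$, so we are
done if $\#S_*\ge\#S/4$. Otherwise, for $\lambda\in[1/3,2/3]$, the set $\{z>\lambda\}$ and its
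complement both have at least $\frac34\#S$ elements. Integrating in $\lambda$,
\[
\tfrac14\chi v\,\#S\le\sum w_{ij}|z_i-z_j|,
\]
where the sum is over the pairs separated by some such level $\lambda$. The pairs that avoid $S_*$
have $|z_i-z_j|\ge1/2$, and they contribute at most $2\mathcal C$. The other pairs have total
weight at most $Cv\,\#S_*\le C\mathcal C/p$. By the Cauchy--Schwarz inequality they contribute at
most $C\mathcal C/\sqrt p$. So $\mathcal C\ge c\sqrt p\,\chi v\,\#S$.
\end{proof}

\section{Proof of Proposition \ref{p.mix}}\label{s.mix}

We keep the setting of Section~\ref{s.random}. Given $\hat H^\pm$, let $F'$ be the first return map
of $\hat H^-\circ F\circ\hat H^+$ to $X'$. We regard each target as a separate box, with the data
$\psi^\pm,\Lambda^\pm$ of the box containing it and with a single site. Then $(X',F')$ is a system
of the same kind as $(X,F)$, with $\eta'=p^{1/d}\eta$ in place of $\eta$. Its weights satisfy
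$w'(S)=|X'_S\setminus F'^{-1}X'_S|$. The next lemma describes one round of the construction.

\begin{lemma}\label{l.round}
Let $\sigma\ge p$ and $0<\chi\le1$. Suppose that $w(S)\ge\sigma v$ for all cuts, and that
$w(S)\ge\chi v\,\#S$ if $\#S\le n/2$. Let $\varphi$ satisfy $\int\varphi=0$, $\|\varphi\|_1\le3$ and
$\|\varphi\|_2\le\eta^{-2d}$. Then there are a realization of $\hat H^\pm$ and a function $\varphi'$
on $X'$, with $\int\varphi'=0$, such that:
\begin{itemize}
\item[a)] $w'$ satisfies the same two bounds, with $v'$ in place of $v$ and with
\[
\sigma'=cK^{-2}\sigma,\qquad\chi'=cK^{-2}\min(1,\chi/\sqrt p);
\]
\item[b)] $\|\varphi'\|_1\le\|\varphi\|_1+o(1)$ and
$\|\varphi'\|_2\le C\min(p^{-1},K^2\chi^{-2})\|\varphi\|_2$;
\item[c)] let $H'$ be any volume-preserving bijection of $X$ that is the identity outside $X'$, and
let $A$ be invariant under $\hat H^+\circ H'\circ\hat H^-\circ F$. Then there is an
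$(H'\circ F')$-invariant set $A'\subset X'$ with $|\int_A\varphi-\int_{A'}\varphi'|=o(1)$,
uniformly in $H'$ and $A$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: few crossing runs have collisions.} Fix a cut $S$. Give the points of $C_i$ the label
$1$ if $i\in S$, and the label $0$ otherwise. Let $\Delta$ be the union of the cells having a
neighbor with the other label, together with the set of points whose label changes under $F$. Then
$|\Delta|\le Cw(S)$. If two points of a box are at distance at most $\eta$ and have different
labels, both lie in $\Delta$. So a path can change label only by leaving a point of $\Delta$.

Consider a crossing run with $\tau\le k$, in which a point $z$ collides with a later point $z'$.
There are three cases.
\begin{itemize}
\item If $z$ has label $0$, the run visits $\Delta$ before $z$.
\item If $z'$ has label $1$, the run visits $\Delta$ at or after $z'$.
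\item Otherwise $z$ and $z'$ have different labels, so $z\in\Delta$.
\end{itemize}
In each case Lemma~\ref{l.collision} applies, conditionally on a part of the path that contains the
visit to $\Delta$. There are at most $Ck^3$ choices for the positions of $z$, $z'$ and this visit.
So these runs have $\Pm$-measure at most $Ck^3\beta\,w(S)$. Since $k^3\beta\le CK^{2d}G^{-0.4}$,
Lemma~\ref{l.flux} shows that this is $o(1)\Phi(S)$. Also $\Phi(S)\ge cK^{-2}p^2v$ is much larger
than $\eta^{8d}$.

Let $Z$ be the volume of the set of points of $X'_S$ whose frozen run is crossing and has
$\tau\le k$. Then $Z\le w'(S)$. By \eqref{e.same} and Lemma~\ref{l.tail},
\begin{equation}\label{e.mean}
\E Z\ge\Phi(S)/2 .
\end{equation}

\smallskip
\emph{Step 2: all the cuts survive.} A frozen run \emph{uses} a block if the moving point lies in
that block when its layer is applied. For a block $\mathfrak b$, let $Z_{\mathfrak b}$ be the part of
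$Z$ that comes from runs not using $\mathfrak b$. It does not depend on the kick in $\mathfrak b$.

Distinct frozen runs are disjoint, apart from their endpoints, and all our maps preserve volume. So
\[
0\le Z-Z_{\mathfrak b}\le|\mathfrak b|\le Cv/G .
\]
Each run counted by $Z$ uses at most $Ck$ blocks, so $\sum_{\mathfrak b}(Z-Z_{\mathfrak b})\le CkZ$.
If $w(S)\ge m\sigma v$, then (I4), \eqref{e.mean} and Lemma~\ref{l.flux} show that $Z<\Phi(S)/4$ with
probability at most
\[
\exp\big(-cK^{-2}p\,m\sigma G/k\big)\le\exp(-mG^{1/2}).
\]
By (I3), at most $2n^{2m+2}$ cuts have $m\sigma v\le w(S)<(m+1)\sigma v$. The number $n$ is bounded by
a power of $G$. Summing over $m\ge1$, we see that with probability $1-o(1)$ all the cuts satisfy
$w'(S)\ge\Phi(S)/4$. By Lemma~\ref{l.flux}, this implies a).

\smallskip
\emph{Step 3: the induced function.} For a path starting at $x_0\in X'$, let $\tau^*$ be the least
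$t\ge0$ such that $t=\tau$, or $t=k$, or the path from $x_0$ to $b_t$ is not regular. Using the frozen
path, define
\[
\varphi^*(x_0)=\sum_{t<\tau^*}\varphi(b_t).
\]
Let $Y\subset X$ be the set of points that are not of the form $b_t$ with $t<\tau^*$, for any frozen
path starting in $X'$. Every other point is of this form in exactly one way.

A point $b$ is outside $Y$ if its backward frozen path reaches $X'$ in fewer than $k$ steps and is
regular until then. By \eqref{e.same}, Lemma~\ref{l.collision}, Lemma~\ref{l.tail} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{e.lost}
\E\int_Y|\varphi|\le Ck^2\beta\|\varphi\|_1+\eta^{4d}\|\varphi\|_2=o(1).
\end{equation}

For every realization, $\|\varphi^*\|_1\le\|\varphi\|_1$ and $\|\varphi^*\|_2^2\le k\|\varphi\|_2^2$.
We now prove that
\begin{equation}\label{e.second}
\E\|\varphi^*\|_2^2\le CK^4\chi^{-4}\|\varphi\|_2^2 .
\end{equation}
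By Lemma~\ref{l.energy} and (I2), $\en(u)\ge cK^{-2}\chi^2\|u\|_2^2$ whenever $\int u=0$. So there is
a solution of $(I-T)u=P^+\varphi$ with $\|u\|_2\le CK^2\chi^{-2}\|\varphi\|_2$. The transition
operator of the refreshed chain $(b_t)$ is $T_b=UP^-P^+$. The function $\zeta=\varphi+UP^-u$
satisfies $\zeta-T_b\zeta=\varphi$ and $\|\zeta\|_2\le CK^2\chi^{-2}\|\varphi\|_2$.

By \eqref{e.same}, the sequence $(b_t)_{t<\tau^*}$ has the same law for frozen and refreshed paths.
For the latter,
\[
\sum_{t<\tau^*}\varphi(b_t)=\zeta(b_0)-\zeta(b_{\tau^*})
+\sum_{t<\tau^*}\big(\zeta(b_{t+1})-T_b\zeta(b_t)\big),
\]
and the last sum is a stopped martingale. Therefore
\[
\E\|\varphi^*\|_2^2\le C\int_{\{x_0\in X'\}}\Big(\zeta(b_0)^2+\sum_{t<\tau}T_b(\zeta^2)(b_t)\Big)\,d\Pm .
\]
For any $\xi\ge0$, stationarity and decomposition according to the last visit to $X'$ give
$\int_{\{x_0\in X'\}}\sum_{t<\tau}\xi(b_t)\,d\Pm\le\int\xi$. So the right side is at most
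$C\|\zeta\|_2^2$, which proves \eqref{e.second}.

By Step 2 and Markov's inequality, there is a realization for which a) holds and the quantities
averaged in \eqref{e.lost} and \eqref{e.second} are at most four times their bounds. We fix it. Then
$|\int\varphi^*|\le\int_Y|\varphi|=o(1)$. Let $\varphi'$ be $\varphi^*$ minus its average on $X'$. This
gives b).

\smallskip
\emph{Step 4: invariant sets.} Let $H'$ and $A$ be as in c). The set $(\hat H^+)^{-1}A$ is invariant
under $H'\circ\hat H^-\circ F\circ\hat H^+$. The first return map of this transformation to $X'$ is
$H'\circ F'$. So $A'=X'\cap(\hat H^+)^{-1}A$ is $(H'\circ F')$-invariant. Moreover, along a frozen run
and for $t<\tau$, we have $b_t\in A$ if and only if $x_0\in A'$. Hence
$\int_{A'}\varphi^*=\int_{A\setminus Y}\varphi$, and c) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.mix}]
Put $j_0=\lceil41d\nu_1\rceil$ and $j_1=11j_0$. Choose $\kappa>0$ so small that $K=G^\kappa$ satisfies
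$K\le p^{-1/(100d)}$ and $K^{-3j_1}\ge p$. We apply Lemma~\ref{l.round} $j_1$ times. This produces
systems $(X_j,F_j)$, functions $\varphi_j$, maps $\hat H_j^\pm$ and numbers $\eta_j,\sigma_j,\chi_j$,
starting from $(X,F)$, $\varphi$ and $\eta$.

We first check the hypotheses. The sites of a box form a connected graph of neighbors. So a cut that
separates two sites of one box has $w(S)\ge v$. Any other cut corresponds to a union of boxes, and has
$w(S)\ge\eta\ge v$. Thus we may take $\sigma_0=1$ and $\chi_0=1/n\ge c\eta^d$. For $j\le j_1$ we have
$\sigma_j=(cK^{-2})^j\ge p$, and $\eta_j=p^{j/d}\eta$ is a bounded power of $G$. The bounds
$\|\varphi_j\|_1\le3$ and $\|\varphi_j\|_2\le\eta_j^{-2d}$ persist by Lemma~\ref{l.round}b).

Next, $\chi_{j+1}\ge\min(cK^{-2},p^{-1/4}\chi_j)$. By the choice of $j_0$, we have $\chi_j\ge cK^{-2}$
for $j\ge j_0$. Lemma~\ref{l.round}b) then gives
\[
\|\varphi_{j_0}\|_2\le\eta^{-1}p^{-2j_0},\qquad
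\|\varphi_{j+1}\|_2\le CK^6\|\varphi_j\|_2\le p^{-1/4}\|\varphi_j\|_2\quad\text{for }j\ge j_0 .
\]
Since $|X_j|\le p^j$, it follows that
\[
\|\varphi_{j_1}\|_1\le p^{j_1/2}\|\varphi_{j_1}\|_2\le\eta^{-1}p^{j_0/2}=o(1).
\]

Extend each $\hat H_j^\pm$ by the identity outside $X_j$, and put
\[
H=\hat H_0^+\circ\cdots\circ\hat H^+_{j_1-1}\circ\hat H^-_{j_1-1}\circ\cdots\circ\hat H_0^- .
\]
This map has the required form. It consists of at most $Cj_1$ finite layers of each sign, and its
radii lie between $\eta_{j_1}^{10d}$ and $\eta$. If $A$ is $(H\circ F)$-invariant, we apply
Lemma~\ref{l.round}c) $j_1$ times and obtain
\[
\Big|\int_A\varphi\,\Big|\le\|\varphi_{j_1}\|_1+o(1)=o(1).\qedhere
\]
\end{proof}

\end{document}
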